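\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{situation}[subsection]{Situation}

\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Ql}{\overline{\mathbf{Q}}_\ell}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

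\begin{document}

\title{The decomposition theorem for adequate moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the morphism from an algebraic stack with affine diagonal to
its adequate moduli space behaves like a proper morphism in $\ell$-adic
cohomology. Over any excellent base on which $\ell$ is invertible, the
direct image commutes with base change. Over a finite field it preserves
purity, so the decomposition theorem holds. In particular, the Riemann
hypothesis holds for every smooth stack with affine diagonal and proper
adequate moduli space. The stack is not assumed to be locally a quotient,
and its stabilizers need not be smooth or linearly reductive.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{section-introduction}

\noindent
The direct image along a proper morphism of schemes commutes with base
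change \cite[XII]{sga4}. Over a finite field it takes pure complexes to
pure complexes \cite{deligne}, and from this Beilinson, Bernstein, Deligne
and Gabber derived the decomposition theorem \cite{bbd}. The morphism
$\pi : \cX \to X$ from an algebraic stack to its moduli space is rarely
proper, or even separated. One would nevertheless like to have the same
theorems for it.

\medskip\noindent
Over the complex numbers this is understood. Kirwan related the
intersection cohomology of a GIT quotient to equivariant cohomology in
\cite{kirwan}. Davison and Meinhardt treated quiver moduli by approximating
$\pi$ by proper maps \cite{davison-meinhardt}, and Davison treated
$2$-Calabi--Yau categories \cite{davison}. The general result is due to
Kinjo \cite{kinjo}: for a complex stack with affine diagonal and a good
moduli space, $R\pi_*$ preserves the weights of mixed Hodge modules. It
rests on the theorem of Alper, Hall and Rydh \cite{ahr} that a stack is
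\'etale locally a quotient near a point with linearly reductive stabilizer.

\medskip\noindent
In positive characteristic linear reductivity is rare, and the moduli
spaces that occur are the adequate moduli spaces of \cite{alper}. The
corresponding local structure statement is posed as
\cite[Conjecture 6.15]{ahl}. We neither use nor prove it. Let
$\pi : \cX \to X$ be an adequate moduli space, of finite type with affine
diagonal, where $X$ is excellent and $\ell$ is invertible on $X$. Our main
result is Theorem \ref{theorem-main}. It says that for a geometric point
$\bar y$ of $X$ and an $\ell$-power torsion sheaf $F$ on $\cX$ we have
$$
(R\pi_*F)_{\bar y} = R\Gamma(\cG, F),
$$
where $\cG$ is the residual gerbe at the closed point of the fibre over
$\bar y$. The last two sections deduce that
\begin{enumerate}
\item $R\pi_*$ commutes with base change
(Theorem \ref{theorem-base-change}), and
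\item over a finite field, $R\pi_*$ preserves purity and the decomposition
theorem holds (Theorem \ref{theorem-weights}).
\end{enumerate}
It follows that the cohomology of smooth stacks with proper adequate moduli
spaces is locally constant in families, including families of mixed
characteristic. Over a finite field it is pure, with Frobenius eigenvalues
independent of $\ell$. To our knowledge these statements were not known for
general adequate moduli spaces outside characteristic zero.

\medskip\noindent
Here is the idea. Write $\cG = [Y/\GL_n]$ with $Y$ affine, and let
$T \subset \GL_n$ be the diagonal torus. By a theorem of Alper, Hall,
Halpern-Leistner and Rydh \cite{ahhlr}, the morphism $[Y/T] \to \cG$
extends to a smooth affine morphism $f : [\Spec A/T] \to \cX$. For
quotients by tori we can argue directly, so the problem is to show that
$f^*$ is injective on cohomology. The usual splitting principle does not
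apply, since we do not know the fibres of $f$ away from $\cG$. However,
they are smooth and affine, and $\GL_n/T$ has homology in the highest
degree possible for an affine variety. Its top homology class is therefore
a section over $\cG$ of the \emph{lowest} cohomology sheaf of
$Rf_!\Lambda$. Adequacy allows us to extend this section to $\cX$, and the
extension splits $f^*$.

\medskip\noindent
The argument needs Poincar\'e duality for $f$. It says nothing about
$p$-torsion coefficients in residue characteristic $p$.

\subsection*{Conventions}
We fix a prime $\ell$, invertible on all schemes and stacks, and put
$\Lambda = \mathbf{Z}/\ell^m$. Excellent rings and spaces are Noetherian.
A sheaf on a stack is a cartesian sheaf of $\Lambda$-modules on the
lisse-\'etale site, and $D^+(\cX)$ denotes the derived category of bounded
below complexes with such cohomology sheaves. We use the six operations of
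\cite{laszlo-olsson} and \cite{liu-zheng}. Pullbacks of sheaves are often
left out of the notation. Finite morphisms are representable.

\section{Setup}
\label{section-setup}

\noindent
We recall the notions of \cite{alper} and the facts about them that we
need.

\begin{definition}
\label{definition-adequate}
A Noetherian algebraic stack $\cX$ is \emph{adequate} if, whenever
$\mathcal{A} \to \mathcal{B}$ is a surjection of quasi-coherent
$\cO_\cX$-algebras, each global section of $\mathcal{B}$ has a positive
power which lifts to a global section of $\mathcal{A}$. A morphism
$\pi : \cX \to X$ to a Noetherian algebraic space is an \emph{adequate
moduli space} if $\cO_X = \pi_*\cO_\cX$ and $\cX \times_X U$ is adequate
for every affine scheme $U$ \'etale over $X$.
\end{definition}

\noindent
A Noetherian stack which is affine over an adequate stack is adequate.

\begin{theorem}
\label{theorem-facts}
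Let $\cX$ be an adequate stack of finite type over a Noetherian ring $R$,
and set $B = \Gamma(\cX, \cO_\cX)$.
\begin{enumerate}
\item The $R$-algebra $B$ is finitely generated, and the global sections
of a coherent sheaf on $\cX$ form a finite $B$-module.
\item For any $B$-algebra $B'$, the map
$B' \to \Gamma(\cX \otimes_B B', \cO)$ has locally nilpotent kernel, and
each element of the target has a positive power in the image.
\item If $\cX$ is an algebraic space, then it is an affine scheme.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (1) and (2) are \cite[Corollary 14.4 and Lemma 12.2]{alper-dejong}.
Part (3) is \cite[Theorem 4.3.1]{alper}.
\end{proof}

\begin{situation}
\label{situation-local}
We are given
\begin{enumerate}
\item an excellent strictly henselian local ring $B$, and
\item an adequate stack $\cX$ of finite type over $B$, with affine
diagonal, such that $\Gamma(\cX, \cO_\cX) = B$.
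\end{enumerate}
\end{situation}

\noindent
Let $\pi : \cX \to X$ be an adequate moduli space, of finite type with
affine diagonal, with $X$ excellent. Let $B$ be the strict local ring of
$X$ at a geometric point $\bar y$. By flat base change
$\cX_B = \cX \times_X \Spec B$ is as in Situation \ref{situation-local}.
Moreover $(R\pi_*F)_{\bar y} = R\Gamma(\cX_B, F)$ for $F \in D^+(\cX)$.

\begin{lemma}
\label{lemma-closed-point}
An adequate stack $\cY$ such that $\Gamma(\cY, \cO_\cY)$ is local has
exactly one closed point.
\end{lemma}

\begin{proof}
There is a closed point, as $\cY$ is Noetherian and nonempty. Suppose that
$\cZ_0$ and $\cZ_1$ are disjoint nonempty closed substacks. The function on
$\cZ_0 \sqcup \cZ_1$ with value $i$ on $\cZ_i$ is idempotent, so by
adequacy it lifts to some $b \in \Gamma(\cY, \cO_\cY)$. Neither $b$ nor
$1 - b$ is a unit, which is impossible in a local ring.
\end{proof}

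\noindent
In Situation \ref{situation-local} we write $\cG \subset \cX$ for the
reduced closed substack supported at the closed point. It is a gerbe over
the field $\kappa = \Gamma(\cG, \cO_\cG)$. By Theorem
\ref{theorem-facts}(1) this field is finite over $B$, hence separably
closed. Every nonempty closed substack of $\cX$ contains $\cG$. In
particular $\cX$ is connected.

\section{Sections}
\label{section-sections}

\noindent
We first prove the main theorem in degree zero. The reduction to connected
components is the one used for proper schemes in \cite[XII]{sga4}. See
\cite{ahr2} for related results on henselian pairs of stacks.

\begin{lemma}
\label{lemma-components}
In Situation \ref{situation-local}, let $\cY \to \cX$ be finite. Then
$\pi_0(\cY \times_\cX \cG) \to \pi_0(\cY)$ is bijective.
\end{lemma}

\begin{proof}
We may assume that $\cY$ is nonempty and connected. The ring
$\Gamma(\cY, \cO_\cY)$ is finite over $B$ by Theorem
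\ref{theorem-facts}(1). It has no nontrivial idempotents, so it is local
because $B$ is henselian. By Lemma \ref{lemma-closed-point}, $\cY$ has
exactly one closed point. As $\cY \to \cX$ is finite, the closed points of
$\cY$ are precisely the points over $\cG$. Thus $\cY \times_\cX \cG$ has
exactly one point.
\end{proof}

\begin{lemma}
\label{lemma-sections}
In Situation \ref{situation-local}, the map
$H^0(\cX, F) \to H^0(\cG, F)$ is bijective for every constructible sheaf
$F$.
\end{lemma}

\begin{proof}
Call a sheaf \emph{elementary} if it is a finite direct sum of sheaves
$q_*M$, where $q : \cY \to \cX$ is finite and $M$ is a finite constant
sheaf. The lemma holds for elementary sheaves by Lemma
\ref{lemma-components}, since $q_*$ commutes with base change.

\medskip\noindent
We claim that $F$ embeds in an elementary sheaf. By excellence we can
stratify $\cX$ by finitely many connected normal locally closed substacks
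$\cU$ on which $F$ is locally constant. For each $\cU$ choose a finite
\'etale cover $\cU' \to \cU$ on which $F$ becomes a constant sheaf $M$.
Let $q : \cY \to \cX$ be the normalization of $\cX$ in $\cU'$. Then $q$ is
finite, $\cY$ is normal, and $j : \cU' \to \cY$ is a dense open immersion.
Hence $j_*M = M$. The map $q^*F \to j_*j^*q^*F = M$ gives a map
$F \to q_*M$ which is injective over $\cU$. Summing over the strata proves
the claim.

\medskip\noindent
Applying the claim twice, we get an exact sequence
$0 \to F \to F^0 \to F^1$ with $F^0$ and $F^1$ elementary. The lemma
follows because both functors are left exact.
\end{proof}

\section{Tori}
\label{section-tori}

\noindent
In this section we treat quotients of affine schemes by split tori. The
first lemma is the familiar contraction principle, compare
\cite{springer}.

\begin{lemma}
\label{lemma-contraction}
Let $A = \bigoplus_{n \geq 0} A_n$ be a finitely generated graded algebra
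over a separably closed field $A_0 = k$, and let $Y = \Spec A$. If a sheaf
$F$ on $[Y/\Gm]$ vanishes at the vertex, then $R\Gamma([Y/\Gm], F) = 0$.
\end{lemma}

\begin{proof}
The action extends to a morphism $a : \mathbf{A}^1 \times Y \to Y$ which
sends $0 \times Y$ to the vertex. The sheaf $a^*F$ vanishes on
$0 \times Y$ and is isomorphic to $\mathrm{pr}_2^*F$ on $\Gm \times Y$.
So it is the kernel of the surjection from $\mathrm{pr}_2^*F$ to its
restriction to $0 \times Y$. Homotopy invariance gives
$R\Gamma(\mathbf{A}^1 \times Y, a^*F) = 0$. Since $a$ has the section
$1 \times Y$, we get $R\Gamma(Y, F) = 0$. By smooth base change the direct
image of $F$ along $[Y/\Gm] \to B\mathbf{G}_{m,k}$ is zero.
\end{proof}

\noindent
The next lemma is proved by a form of approximation by proper maps, an
idea used in \cite{davison-meinhardt}.

\begin{lemma}
\label{lemma-fibre}
Let $A$ be a $\mathbf{Z}$-graded ring, finitely generated over a strictly
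henselian Noetherian local ring $A_0$. Let $F$ be a sheaf on
$\cW = [\Spec A/\Gm]$ which vanishes on the closed fibre of
$\cW \to \Spec A_0$. Then $R\Gamma(\cW, F) = 0$.
\end{lemma}

\begin{proof}
Fix $i \geq 0$ and $N$ with $i \leq 2N - 2$. Give
$C = A[u_1, \ldots, u_N, v_1, \ldots, v_N]$ the $\mathbf{Z}^2$-grading
$$
\deg A_n = (n, -n), \qquad \deg u_j = (1, 0), \qquad \deg v_j = (0, 1).
$$
The ring $D = \bigoplus_{r \geq 0} C_{(r, r)}$ is the ring of invariants of
a copy of $\Gm$, so it is finitely generated over $D_0 = A_0$. Let
$\cU \subset [\Spec C/\Gm^2]$ be the complement of the zero locus of $D_+$.
There are natural morphisms
$$
\cW \longleftarrow \cU \xrightarrow{\ q\ } P = \Proj D.
$$

\medskip\noindent
We claim that $H^i(\cW, F) \to H^i(\cU, F)$ is injective. As
$u_jv_{j'} \in D_+$, the stack $\cU$ contains the open substack $\cU'$
where $u \neq 0$ and $v \neq 0$. The morphism
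$$
\cU' \longrightarrow [\Spec A/\Gm^2] \cong \cW \times B\Gm
$$
is a composition of two bundles with fibre $\mathbf{A}^N \setminus 0$, so
it induces an isomorphism on $H^i$. The projection
$\cW \times B\Gm \to \cW$ has a section. The claim follows.

\medskip\noindent
It remains to show that $R\Gamma(P, Rq_*F) = 0$. By proper base change it
is enough to show that $Rq_*F$ vanishes on the closed fibre of $P$. The
scheme $P$ is covered by the opens $D_+(g)$, where
$g = a u^\alpha v^\beta$ with $a \in A_n$ and
$|\alpha| + n = |\beta| - n > 0$. Such a $g$ has two homogeneous factors
$w_1, w_2$ with linearly independent degrees. Indeed, take some $u_j$ and
$v_{j'}$ if $n = 0$, take $a$ and some $v_j$ if $n > 0$, and take $a$ and
some $u_j$ if $n < 0$. These are units of $C_g$. Put
$C' = C_g/(w_1 - 1, w_2 - 1)$. Then
$$
\Spec C' \longrightarrow [\Spec C_g/\Gm^2] = q^{-1}(D_+(g))
$$
is a torsor under a finite diagonalizable group scheme. Every homogeneous
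element of $C_g$ has a positive power which is a Laurent monomial in
$w_1, w_2$ times an element of degree zero. Hence $\Spec C'$ is finite over
$D_+(g)$, and so are all the terms of the \v{C}ech nerve of this torsor.
The direct images of $F$ from these terms vanish on the closed fibre of
$D_+(g)$. By cohomological descent, so does $Rq_*F$.
\end{proof}

\begin{situation}
\label{situation-torus}
Let $T$ be a split torus acting on a finitely generated algebra $A$ over a
Noetherian ring, and let $I \subset A$ be an invariant ideal. We put
$\cW = [\Spec A/T]$ and $\cW_0 = [\Spec(A/I)/T]$, and we write
$\rho : \cW \to \Spec A^T$ for the natural morphism.
\end{situation}

\begin{lemma}
\label{lemma-torus}
In Situation \ref{situation-torus}, if $F \in D^+(\cW)$ vanishes on
$\cW_0$, then $R\rho_*F$ vanishes on $V(I^T)$.
\end{lemma}

\begin{proof}
Suppose first that $T = \Gm$. We may assume that $F$ is a sheaf. Passing to
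a stalk, we may assume that $A_0 = A^T$ is strictly henselian with maximal
ideal $\mathfrak{m} \supset I_0$. We must show that $R\Gamma(\cW, F) = 0$.
By Lemma \ref{lemma-fibre}, applied to the kernel of restriction to the
closed fibre, we may replace $A$ by $(A/\mathfrak{m}A)_{\mathrm{red}}$.
Now $A$ is reduced, $A_0$ is a field, and $I \neq A$.

\medskip\noindent
If $A_nA_{-n} \neq 0$ for some $n > 0$, then there is a unit $w$ of degree
$n$. For a nonzero homogeneous element $a$, the element $a^nw^{-\deg a}$ of
$A_0$ is nonzero, so $a$ is a unit. Thus $I = 0$ and $F = 0$. Otherwise any
product of homogeneous elements of positive and of negative degree is
nilpotent, hence zero. Then $\Spec A$ is the union of the two cones
$V(A_{<0})$ and $V(A_{>0})$, which meet only at the vertex. The vertex lies
in $V(I)$, so $F$ is the direct sum of its restrictions to the two cones.
We conclude by Lemma \ref{lemma-contraction}.

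\medskip\noindent
In general write $T = T' \times \Gm$ and factor $\rho$ through
$\rho' : \cW \to [\Spec A^{\Gm}/T']$. By smooth base change and the case
just treated, $R\rho'_*F$ vanishes on the zero locus of $I^{\Gm}$. Now use
induction on the rank.
\end{proof}

\noindent
We shall use Gabber's theorem \cite{gabber}: if $(R, J)$ is a henselian
pair, then $R\Gamma(\Spec R, K) = R\Gamma(\Spec R/J, K)$ for all
$K \in D^+(\Spec R)$.

\begin{lemma}
\label{lemma-neighbourhood}
In Situation \ref{situation-torus}, let $R$ run through the \'etale
$A^T$-algebras with $R/I^TR = A^T/I^T$. Then for $F \in D^+(\cW)$ we have
$$
\operatorname{colim}_R H^i(\cW \otimes_{A^T} R, F) = H^i(\cW_0, F).
$$
\end{lemma}

\begin{proof}
By the triangle for restriction to $\cW_0$, we may assume that $F$ vanishes
on $\cW_0$. The filtered colimit of the rings $R$ is the henselization
$R^h$ of $A^T$ along $I^T$. So the left side is
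$H^i(\Spec R^h, R\rho_*F)$. This is zero by Lemma \ref{lemma-torus} and
Gabber's theorem.
\end{proof}

\section{Charts}
\label{section-charts}

\begin{lemma}
\label{lemma-gerbe}
In Situation \ref{situation-local} we have $\cG = [Y/\GL_n]$ for some $n$
and some affine $\kappa$-scheme $Y$.
\end{lemma}

\begin{proof}
There is a finite extension $\kappa'/\kappa$ with $\cG_{\kappa'} = BG$,
where $G$ is an affine group scheme of finite type. Push a faithful
representation of $G$ forward along the finite flat morphism $BG \to \cG$.
This gives a vector bundle on $\cG$ whose pullback to $BG$ surjects onto
the representation, and is therefore faithful. Its frame bundle $Y$ is thus
an algebraic space. Being affine over $\cX$, it is adequate. So it is
affine by Theorem \ref{theorem-facts}(3).
\end{proof}

\noindent
Fix such a presentation, and let $T \subset \GL_n$ be the diagonal torus.
Put
$$
\nu = n(n-1)/2, \qquad d = 2\nu, \qquad
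f_0 : \cW_0 = [Y/T] \longrightarrow \cG.
$$
The morphism $f_0$ is a base change of $g : BT_\kappa \to B\GL_{n,\kappa}$.
It is smooth and affine of relative dimension $d$, with fibre $\GL_n/T$.
Let $t_1, \ldots, t_n \in H^2(\cW_0, \Lambda(1))$ be the Chern classes of
the standard characters of $T$, and put
$$
e_0 = t_1^{n-1} t_2^{n-2} \cdots t_{n-1} \in H^d(\cW_0, \Lambda(\nu)).
$$
On the flag variety this monomial is, up to sign, the class of a point.
Since $\GL_n/T$ is an affine space bundle over the flag variety, the
restriction of $e_0$ to a geometric fibre of $f_0$ is a basis of
$H^d(\GL_n/T, \Lambda(\nu)) \cong \Lambda$.

\begin{theorem}
\label{theorem-chart}
In Situation \ref{situation-local} there is a smooth affine morphism
$$
f : \cW = [\Spec A/T] \longrightarrow \cX
$$
whose restriction to $\cG$ is isomorphic to $f_0$.
\end{theorem}

\begin{proof}
This is a special case of the local structure theorem for pairs,
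\cite[Theorem 1.3]{ahhlr}, together with its refinement stated in
\cite[Section 1]{ahhlr}. The former applies to a closed substack $\cX_0$ of
a quasi-separated stack $\cX$ with affine stabilizers and of finite type
over an excellent base. It extends any smooth morphism $\cW_0 \to \cX_0$
with linearly fundamental source to a smooth morphism $\cW \to \cX$, where
$\cW$ is a quotient of an affine scheme by a general linear group. Our
$\cW_0 = [Y/T]$ is linearly fundamental, with diagonalizable stabilizers.
As $f_0$ is affine and $\cX$ has affine diagonal, the refinement allows us
to replace $\cW$ by an \'etale neighbourhood of $\cW_0$ which is affine
over $\cX$ and is a quotient of an affine scheme by $T$.
\end{proof}

\begin{remark}
The cited theorem imposes linear reductivity only on $\cW_0$, not on $\cG$.
We use the torus of $\GL_n$ rather than a torus of the stabilizer because
$f_0$ is then smooth even when the stabilizer is not, and because no
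denominators appear in $e_0$.
\end{remark}

\section{Splitting}
\label{section-splitting}

\noindent
The following lemma is the central step. It makes no assumption on the
fibres of $f$ outside $\cG$ beyond smoothness and affineness.

\begin{lemma}
\label{lemma-splitting}
In Situation \ref{situation-local}, let $f : \cW \to \cX$ be a morphism.
Assume that
\begin{enumerate}
\item $f$ is smooth and affine,
\item the restriction of $f$ to $\cG$ is $f_0$, and
\item $e_0$ extends to a class $e \in H^d(\cW, \Lambda(\nu))$.
\end{enumerate}
Then $f^* : H^i(\cX, F) \to H^i(\cW, F)$ is split injective for all $i$ and
all $F \in D^+(\cX)$.
\end{lemma}

\begin{proof}
We may replace $\cW$ by the open and closed substack on which $f$ has
relative dimension $d$. The geometric fibres of $f$ are then smooth affine
schemes of pure dimension $d$, or empty. By Artin vanishing and Poincar\'e
duality \cite[XIV and XVIII]{sga4}, their compactly supported cohomology
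vanishes in degrees below $d$. Since $Rf_!$ commutes with base change, we
have $R^jf_!\Lambda = 0$ for $j < d$. Therefore
\begin{equation}
\label{equation-lowest}
\Hom\bigl(\Lambda, Rf_!\Lambda(\nu)[d]\bigr)
= H^0\bigl(\cX, R^df_!\Lambda(\nu)\bigr)
= H^0\bigl(\cG, R^df_{0!}\Lambda(\nu)\bigr).
\end{equation}
The second equality is Lemma \ref{lemma-sections} for the constructible
sheaf $R^df_!\Lambda(\nu)$.

\medskip\noindent
By Poincar\'e duality on $\GL_n/T$ there is a class
$$
\alpha \in H^d_c\bigl((\GL_n/T)_\kappa, \Lambda(\nu)\bigr)
\quad\text{with}\quad
\Tr(e_0 \cup \alpha) = 1.
$$
Every sheaf on $B\GL_{n,\kappa}$ is constant, because $\GL_n$ is connected
and $\kappa$ is separably closed. So $\alpha$ is a global section of
$R^dg_!\Lambda(\nu)$. Pull it back to $\cG$, and let
$a : \Lambda \to Rf_!\Lambda(\nu)[d]$ be the morphism corresponding to it
under (\ref{equation-lowest}). Consider the composition
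$$
\Lambda \xrightarrow{\ a\ } Rf_!\Lambda(\nu)[d]
\xrightarrow{\ e\ } Rf_!\Lambda(d)[2d]
\xrightarrow{\ \Tr_f\ } \Lambda.
$$
It is an element of $H^0(\cX, \Lambda)$. The trace map commutes with base
change, so the value of this element at a geometric point of $\cG$ is
$\Tr(e_0 \cup \alpha) = 1$. As $\cX$ is connected, the composition is the
identity.

\medskip\noindent
Since $f$ is smooth, we have $f^! = f^*(d)[2d]$, and $\Tr_f$ is the counit
$Rf_!f^!\Lambda \to \Lambda$. We have just shown that it has a section.
Hence the map
$$
\Hom(\Lambda, F[i]) \longrightarrow \Hom(Rf_!f^!\Lambda, F[i])
= \Hom(f^!\Lambda, f^!F[i]) = \Hom(\Lambda, f^*F[i])
$$
has a retraction. This map is $f^*$.
\end{proof}

\section{The main result}
\label{section-main}

\begin{theorem}
\label{theorem-main}
In Situation \ref{situation-local}, let $\cZ \subset \cX$ be a nonempty
closed substack, for instance $\cG$. Then
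$$
R\Gamma(\cX, F) \longrightarrow R\Gamma(\cZ, F)
$$
is an isomorphism for every $F \in D^+(\cX)$.
\end{theorem}

\begin{proof}
By the triangle for restriction to $\cZ$, it suffices to show that
$H^i(\cX, F) = 0$ when $F$ vanishes on $\cZ$. Such an $F$ vanishes on
$\cG$. Let $c \in H^i(\cX, F)$.

\medskip\noindent
Choose $f : \cW = [\Spec A/T] \to \cX$ as in Theorem \ref{theorem-chart},
and let $I \subset A$ be the ideal of $\cW_0 = f^{-1}(\cG)$. The algebra
$A$ is finitely generated over $B$, so we are in Situation
\ref{situation-torus}. Apply Lemma \ref{lemma-neighbourhood} to $f^*F$ and
to $\Lambda(\nu)$. We find an \'etale $A^T$-algebra $R$ with
$R/I^TR = A^T/I^T$ such that, on $\cW' = \cW \otimes_{A^T} R$, the pullback
of $c$ is zero and the class $e_0$ extends.

\medskip\noindent
The morphism $\cW' \to \cX$ is still smooth and affine, and its restriction
to $\cG$ is still $f_0$. Thus $c = 0$ by Lemma \ref{lemma-splitting}.
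\end{proof}

\noindent
This extends Gabber's theorem from affine schemes to adequate stacks.

\begin{corollary}
\label{corollary-henselian}
Let $\cX$ be an adequate stack with affine diagonal, of finite type over
an excellent ring $B = \Gamma(\cX, \cO_\cX)$. Let $\cZ \subset \cX$ be a
closed substack, and let $J$ be the kernel of
$B \to \Gamma(\cZ, \cO_\cZ)$. If $(B, J)$ is a henselian pair, then
$R\Gamma(\cX, F) = R\Gamma(\cZ, F)$ for every $F \in D^+(\cX)$.
\end{corollary}

\begin{proof}
We may assume that $F$ vanishes on $\cZ$. Let $B'$ be the strict local ring
at a point of $V(J)$. By flat base change $B'/JB'$ embeds in
$\Gamma(\cZ_{B'}, \cO)$, so $\cZ_{B'}$ is nonempty. Theorem
\ref{theorem-main} gives $R\Gamma(\cX_{B'}, F) = 0$. Thus the direct image
of $F$ on $\Spec B$ vanishes on $V(J)$, and Gabber's theorem applies.
\end{proof}

\section{Base change}
\label{section-base-change}

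\begin{situation}
\label{situation-proper}
Let $S$ be an excellent scheme, and let $h : \cX \to S$ be a composition
$$
\cX \xrightarrow{\ \pi\ } X \longrightarrow S,
$$
where $\pi$ is an adequate moduli space, of finite type with affine
diagonal, and $X$ is an algebraic space proper over $S$.
\end{situation}

\noindent
The case $X = S$ is included.

\begin{theorem}
\label{theorem-base-change}
In Situation \ref{situation-proper}, let $u : S' \to S$ be a morphism of
excellent schemes, and let $h' : \cX \times_S S' \to S'$ be the base change
of $h$. Then $u^*Rh_*F \to Rh'_*F$ is an isomorphism for every
$F \in D^+(\cX)$.
\end{theorem}

\begin{proof}
By proper base change for $X \to S$, it suffices to show that $R\pi_*$
commutes with the base change $X' = X \times_S S' \to X$. Choose a
geometric point of $X'$. Let $B \to B'$ be the resulting map of strict
local rings of $X$ and $X'$, with residue fields $k \subset k'$. We must
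show that $R\Gamma(\cX_B, F) \to R\Gamma(\cX_{B'}, F)$ is an isomorphism.

\medskip\noindent
The stack $\cX_{B'}$ is adequate, being affine over $\cX_B$. Put
$B'' = \Gamma(\cX_{B'}, \cO)$. By Theorem \ref{theorem-facts}, $B''$ is
nonzero, finitely generated and integral over $B'$, and its idempotents lie
in the image of $B'$. So $B''$ is a finite local $B'$-algebra. It follows
that $\cX_{B'}$ is as in Situation \ref{situation-local} over $B''$, and
that its closed point lies in $\cX_{k'}$.

\medskip\noindent
By Theorem \ref{theorem-main}, applied to $\cX_B$ and to $\cX_{B'}$, our
map is identified with $R\Gamma(\cX_k, F) \to R\Gamma(\cX_{k'}, F)$. This
is an isomorphism, because cohomology is invariant under extension of
separably closed fields.
\end{proof}

\begin{corollary}
\label{corollary-smooth}
In Situation \ref{situation-proper}, assume that $h$ is smooth. Then each
$R^ih_*\Lambda$ is locally constant and constructible, and its stalk at a
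geometric point $\bar s$ is $H^i(\cX_{\bar s}, \Lambda)$.
\end{corollary}

\begin{proof}
Constructibility follows from Gabber's finiteness theorem
\cite[XIII]{ilo}, applied to the \v{C}ech nerve of a smooth cover of $\cX$.
The stalks are given by Theorem \ref{theorem-base-change}. It remains to
show that the specialization maps are bijective. By the same theorem we may
assume that $S = \Spec V$, where $V$ is a complete discrete valuation ring
with algebraically closed residue field $k$.

\medskip\noindent
Let $\overline{K}$ be an algebraic closure of the fraction field, and let
$\overline{V}$ be the normalization of $V$ in $\overline{K}$. It is the
union of complete discrete valuation rings $V'$ finite over $V$. By smooth
base change the direct image of $\Lambda$ along
$\cX_{\overline{K}} \to \cX_{\overline{V}}$ is $\Lambda$. Hence
$$
H^i(\cX_{\overline{K}}, \Lambda) = H^i(\cX_{\overline{V}}, \Lambda)
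= \operatorname{colim}_{V'} H^i(\cX_{V'}, \Lambda).
$$
By Theorem \ref{theorem-base-change}, every term of the colimit maps
isomorphically to $H^i(\cX_k, \Lambda)$.
\end{proof}

\section{Weights}
\label{section-weights}

\noindent
We now work with stacks of finite type over $\Fq$, and a bar denotes base
change to $\overline{\mathbf{F}}_q$. Weights are taken with respect to a
fixed isomorphism $\iota : \Ql \to \mathbf{C}$. A constructible complex $K$
has weights $\leq w$ if each $\mathcal{H}^i(K)$ has pointwise weights
$\leq w + i$. It has weights $\geq w$ if its Verdier dual has weights
$\leq -w$, and it is pure of weight $w$ if both conditions hold.

\medskip\noindent
We use the following results, proved in \cite{deligne} and \cite{bbd} for
schemes, and by Sun \cite{sun-l-series, sun-decomposition} for stacks with
affine stabilizers.
\begin{enumerate}
\item[(W1)] Derived direct image preserves the property of having weights
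$\geq w$.
\item[(W2)] A bounded complex $K$ has weights $\leq w$ if and only if each
${}^pH^i(K)$ has weights $\leq w + i$.
\item[(W3)] Over $\overline{\mathbf{F}}_q$, a bounded pure complex is the
direct sum of its shifted perverse cohomology sheaves, and these are
semisimple.
\end{enumerate}

\begin{theorem}
\label{theorem-weights}
Let $\pi : \cX \to X$ be an adequate moduli space with affine diagonal,
where $\cX$ and $X$ are of finite type over $\Fq$. Let
$F \in D^b_c(\cX, \Ql)$ be pure of weight $w$, and put $K = R\pi_*F$. Then
\begin{enumerate}
\item $K$ is pure of weight $w$,
\item each ${}^pH^i(K)$ is pure of weight $w + i$, and is semisimple on
$\overline{X}$, and
\item for every $r$ there is an isomorphism on $\overline{X}$
$$
{}^p\tau_{\leq r} K \cong \bigoplus\nolimits_{i \leq r} {}^pH^i(K)[-i].
$$
\end{enumerate}
\end{theorem}

\noindent
We truncate in (3) because $K$ is usually unbounded above.

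\begin{proof}
By (W1), $K$ has weights $\geq w$. For the other inequality let $y$ be a
closed point of $X$. Weights are unchanged by a finite extension of $\Fq$.
So we may assume that $y$ is rational, and that the residual gerbe at the
closed point of the fibre over $\bar y$ comes from a closed substack
$BG \subset \cX$, with $G$ an affine group scheme over $\Fq$. The
restriction map
$$
K_{\bar y} \longrightarrow R\Gamma(B\overline{G}, F)
$$
commutes with Frobenius. It is an isomorphism. To see this, choose a model
of $F$ over the ring of integers of a finite extension of
$\mathbf{Q}_\ell$. For this model both sides have finitely generated
cohomology modules, and the map is an isomorphism modulo a uniformizer by
Theorem \ref{theorem-main}. Nakayama's lemma then applies to its cone.

\medskip\noindent
Let $G^0$ be the reduced identity component of $G$. For a $\Ql$-sheaf on
$BG$ with stalk $M$ we have
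$$
H^a(B\overline{G}, M) =
\bigl(H^a(B\overline{G}{}^0, \Ql) \otimes M\bigr)^{\pi_0(\overline{G})}.
$$
The group $H^a(B\overline{G}{}^0, \Ql)$ is pure of weight $a$, since it
embeds in the cohomology of the classifying stack of a maximal torus. Hence
$H^a(B\overline{G}, \mathcal{H}^b(F))$ has weights $\leq w + a + b$. By the
hypercohomology spectral sequence, $\mathcal{H}^i(K)_{\bar y}$ has weights
$\leq w + i$. This proves (1).

\medskip\noindent
For fixed $i$ and large $N$ we have ${}^pH^i(K) = {}^pH^i(\tau_{\leq N}K)$.
The complex $\tau_{\leq N}K$ is bounded and has weights $\leq w$. So
${}^pH^i(K)$ has weights $\leq w + i$ by (W2). The same argument, applied
to the truncation $\tau_{\geq -N}$ of the dual of $K$, gives the opposite
inequality. By (W2) and its dual, the bounded complex ${}^p\tau_{\leq r}K$
is pure of weight $w$. Now (2) and (3) follow from (W3).
\end{proof}

\noindent
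If $\cX$ is smooth, then $\Ql$ is pure of weight $0$. We end with two
consequences in this case. The first is the Riemann hypothesis.

\begin{corollary}
\label{corollary-riemann}
Let $\cX$ be a smooth stack of finite type over $\Fq$ with affine diagonal
and with a proper adequate moduli space. Then the characteristic polynomial
of geometric Frobenius on $H^i(\overline{\cX}, \mathbf{Q}_\ell)$ has
rational coefficients and is independent of $\ell$. All its complex roots
have absolute value $q^{i/2}$.
\end{corollary}

\begin{proof}
For large $r$ we have
$H^i(\overline{\cX}, \Ql) = H^i(\overline{X}, {}^p\tau_{\leq r}R\pi_*\Ql)$.
This is pure of weight $i$, since $X$ is proper and the complex is pure by
Theorem \ref{theorem-weights}.

\medskip\noindent
We may assume that $\cX$ has pure dimension $\delta$. Let
$\alpha_{ij} \in \mathbf{C}$ be the images under $\iota$ of the eigenvalues
on $H^i$. The trace formula \cite{behrend, sun-l-series} says that for
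$s \geq 1$
$$
q^{-s\delta} \, \#\cX(\mathbf{F}_{q^s})
= \sum\nolimits_{i, j} (-1)^i \alpha_{ij}^{-s},
$$
where points are weighted by the inverse orders of their automorphism
groups, and the series converges absolutely. Compare two choices of
$(\ell, \iota)$, and suppose that $i$ is the least degree in which the
multisets $\{\alpha_{ij}\}_j$ differ. Subtract the two formulas and
multiply by $q^{si/2}$. The terms of degree greater than $i$ contribute
$O(q^{-s/2})$. So a nontrivial finite linear combination of sequences
$z^s$, with distinct $z$ of absolute value $1$, tends to zero. This is
impossible by Vandermonde's determinant. Thus the multisets are independent
of $(\ell, \iota)$. In particular they are stable under all automorphisms
of $\mathbf{C}$, which gives rationality.
\end{proof}

\noindent
The second is an analogue of the result of \cite{kirwan}.

\begin{corollary}
\label{corollary-intersection}
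In the situation of Theorem \ref{theorem-weights}, assume that $\cX$ is
smooth and geometrically irreducible. Then $IH^i(\overline{X}, \Ql)$ is a
direct summand of $H^i(\overline{\cX}, \Ql)$ for every $i$.
\end{corollary}

\begin{proof}
The space $\overline{X}$ is integral, say of dimension $\delta$. Put
$K = R\pi_*\Ql$. Then $\mathcal{H}^0(K) = \Ql$, because the stacks of
Situation \ref{situation-local} are connected. Hence ${}^pH^\delta(K)$
restricts to $\Ql[\delta]$ on a dense smooth open subspace. It is
semisimple on $\overline{X}$, so it has the intersection complex of
$\overline{X}$ as a direct summand. Apply Theorem
\ref{theorem-weights}(3) with $r$ large and take cohomology.
\end{proof}

\end{document}
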